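\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{{\mathcal C}}
\newcommand\cF{{\mathcal F}}
\newcommand\cO{{\mathcal O}}
\newcommand\bF{{\mathbf F}}
\newcommand\ov{\overline}
\newcommand\wt{\widetilde}
\newcommand\dra{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Dominant rational maps between moduli spaces\\ of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

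Let $\cF_{2d}$ be the moduli space of complex $K3$ surfaces with a primitive nef line bundle of degree $2d$. It is a $19$-dimensional variety, of general type for $d>61$ by Gritsenko, Hulek and Sankaran~\cite{ghs}. The Torelli theorem provides two kinds of maps between these spaces. There are finite covers $\cF_{2dk^2}\to\cF_{2d}$, which go back to work of O'Grady~\cite{og1} and Kond\=o~\cite{kondo} on the Kodaira dimension. There are also involutions of $\cF_{2d}$, which send a very general surface to its Fourier--Mukai partners~\cite{oguiso,stellari}. Are there other dominant rational maps $\cF_{2e}\dra\cF_{2d}$? There are many if $\cF_{2d}$ is unirational, as happens for small $d$. We will show that for large $d$ there are no others, whatever the value of $e$ and the degree of the map.

We begin by describing the known maps. Let $U$ be the hyperbolic plane and
\begin{equation}
\Lambda_d:=U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle .
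\end{equation}
Let $D_d$ be one of the two components of
\[
\{[\sigma]\in\PP(\Lambda_d\otimes\CC)\mid(\sigma,\sigma)=0,\ (\sigma,\ov\sigma)>0\}.
\]
Let $O^+(\Lambda_d)$ be the group of isometries preserving $D_d$, and $\wt O^+(\Lambda_d)$ the subgroup acting trivially on $\Lambda_d^\vee/\Lambda_d$. Then $\cF_{2d}=\Gamma_d\backslash D_d$, where $\Gamma_d$ is the image of $\wt O^+(\Lambda_d)$ in $\Aut(D_d)$. Multiplication by $k$ on the last summand is an isometric embedding $\iota_k\colon\Lambda_{dk^2}\to\Lambda_d$. With compatible choices of components it induces a finite map
\begin{equation}
\pi_k\colon\cF_{2dk^2}\longrightarrow\cF_{2d}.
\end{equation}
The group $W_d:=O^+(\Lambda_d)/\pm\wt O^+(\Lambda_d)$ acts faithfully on $\cF_{2d}$. For $d>1$ it is isomorphic to $(\ZZ/2)^{\tau(d)-1}$, where $\tau(d)$ is the number of primes dividing $d$, see~\cite{oguiso,stellari}.

\begin{thm}\label{thmk3}
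There exists $d_0$ such that the following holds for all $d\ge d_0$ and all $e\ge1$. A dominant rational map $\cF_{2e}\dra\cF_{2d}$ exists if and only if $e=dk^2$ for a positive integer $k$. In that case there are exactly $2^{\tau(d)-1}$ such maps, namely the maps $h\circ\pi_k$ with $h\in W_d$.
\end{thm}

We will deduce this from a superrigidity theorem for rational maps. Call a bounded symmetric domain {\it admissible} if it is irreducible, of tube type and of rank at least $2$. Thus the admissible domains are those attached to $SO(2,n)$ with $n\ge3$, to $Sp(2r,\RR)$, $SU(r,r)$ and $SO^*(4r)$ with $r\ge2$, and to $E_{7(-25)}$. A {\it lattice} in $\Aut(D)$ is a discrete subgroup of finite covolume. It may have torsion, and it may or may not be cocompact.

\begin{thm}\label{thmmain}
Let $D$ be an admissible domain. Apart from finitely many conjugacy classes, every lattice $\Gamma<\Aut(D)$ has the following property. Let $D'$ be any admissible domain, $\Gamma'<\Aut(D')$ any lattice, and
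\[
f\colon\Gamma'\backslash D'\dra\Gamma\backslash D
\]
a dominant rational map. Then $f$ is induced by an isomorphism $g\colon D'\to D$ such that $g\Gamma'g^{-1}\subset\Gamma$. In particular $f$ is a finite morphism.
\end{thm}

In other words every inclusion of the field of modular functions for $\Gamma$ into another such field comes from an inclusion of groups. The list of exceptions does not depend on the source. For example, if $d$ is large then $\cF_{2d}$ is dominated by no orthogonal modular variety of dimension greater than $19$ and by no Siegel modular variety, with any level structure. Our proof gives no explicit value for $d_0$, and we do not treat domains which are not of tube type.

Let us compare this with what was known. If $f$ lifts to a holomorphic map $D'\to D$, then it defines a homomorphism $\Gamma'\to\Gamma$ and the conclusion follows from Margulis' superrigidity~\cite{margulis}, see also~\cite{mok1}. A rational map defines a homomorphism only on the fundamental group of an unspecified Zariski-open set, because it may send a divisor to a cusp or into the branch locus. By Kobayashi and Ochiai~\cite{ko} a given variety has finitely many dominant maps to a given variety of general type, but their theorem does not identify the maps. The closest results that we know are those of Freitag~\cite{freitag}, Weissauer~\cite{weissauer} and Tsuyumine~\cite{tsuyumine}, which determine the birational automorphisms of Siegel modular varieties of large genus. They use holomorphic tensors to show that all divisors are of general type, and hence cannot be contracted. That argument says nothing about the ramification of a map of higher degree. We know of no earlier classification of dominant rational maps of arbitrary degree in this setting.

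The proof has three parts. The tangent vectors of $D$ of non-maximal rank form a field of hypersurface cones; for $D_d$ these are the cones of isotropic vectors. First we construct a symmetric differential which defines this field of cones and is holomorphic on a smooth projective model of $\Gamma\backslash D$. This is the main point. It requires a modular form with very high vanishing, relative to its weight, at all cusps and all fixed points. Forms with high vanishing at the cusps have been obtained by raising the level, see Nadel~\cite{nadel} and Brunebarbe~\cite{brunebarbe}, but here we are not allowed to change $\Gamma$. We observe that the base locus of the Jacobians of modular forms bounds all the poles at once, and we prove that this base locus is numerically small by means of the convergence theorem of~\cite{seven}. Secondly, an ergodic argument in the manner of Mok~\cite{mok1,mok2} shows that every symmetric differential on the source vanishes on its field of cones. Thus $f$ respects the cones, and therefore it is locally given by a single projective transformation $g$. Thirdly, in the case of $K3$ surfaces we determine $g$ from the fact that it conjugates monodromy reflections to integral isometries. This test was used by O'Grady~\cite{og2} to identify an isometry relating two period maps.

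Section~(\ref{prelim}) collects the facts that we need on modular forms and on the cones. In Section~(\ref{tensors}) we construct the symmetric differential. The last section contains the remaining two parts.

\vskip 2mm\noindent
{\bf Notation:} $D\subset\CC^n$ is an admissible domain of rank $r$ in its Harish-Chandra realization, $o$ is the origin and $\check D$ is the compact dual. We set $G:=\Aut(D)$. Its identity component $G^0$ is simple, centre-free, of real rank $r$ and of index at most $2$. We set $X:=\Gamma\backslash D$. Primes denote the same objects for the source of a map. A {\it symmetric differential} of degree $p$ is a holomorphic section of $\Sym^p\Omega^1$, viewed as a function on tangent vectors.

\section{Modular forms and the cones $\cC_z$}\label{prelim}

\subsection{Modular forms}\label{forms}

Let $K(z,w)$ be the Bergman kernel of $D$. Lengths and distances on $D$ refer to the Bergman metric. We set
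\[
\omega:=\frac{i}{2\pi}\partial\ov\partial\log K(z,z),\qquad d\mu:=K(z,z)\,dV,
\]
where $dV$ is Lebesgue measure. Both are $G$-invariant, so $\omega^n$ is a constant multiple of $d\mu$. A {\it form of weight $k$} is a holomorphic section $F$ of $(\Omega^n_D)^{\otimes k}$. We identify it with a function, and its invariant norm is $\|F\|(z)=|F(z)|K(z,z)^{-k/2}$. The Chern form of this norm is $k\omega$. A $\Gamma$-invariant form is {\it modular}.

Every lattice $\Gamma<G$ is arithmetic~\cite{margulis}, and so the following hold.
\begin{itemize}
\item[(M1)] (Baily--Borel~\cite{bb}.) $X$ is Zariski-open in a normal projective variety $X^*$, and $X^*\setminus X$ has codimension at least $2$. Modular forms of a given weight form a finite-dimensional space. For sufficiently divisible $k$ there is a very ample line bundle $L_k$ on $X^*$ which pulls back to $(\Omega^n_D)^{\otimes k}$, and the sections of $L_k^{\otimes m}$ are the modular forms of weight $km$.
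\item[(M2)] (Mumford~\cite{mumford}.) The self-intersection of $L_k$ is $k^n\int_X\omega^n$.
\item[(M3)] (Theorem~3.1 and Proposition~3.4 of~\cite{mumford}.) Let $\Gamma<G^0$ be neat, and let $\ov X$ be a smooth toroidal compactification with normal crossing boundary. The invariant norm of a symmetric differential on $\ov X$ is locally $O(|\log|t||^N)$ for some $N$, where $t$ is a local equation of the boundary.
\end{itemize}

\begin{lmm}\label{below}
Let $s$ generate $L_k$ near $x\in X^*$. Then $\|s\|$ is bounded below by a positive constant on the intersection of $X$ with a neighbourhood of $x$.
\end{lmm}
\begin{proof}
The function $-\log\|s\|$ is continuous and plurisubharmonic away from $X^*\setminus X$. That set has codimension at least $2$ in a normal space. By the extension theorem of Grauert and Remmert~\cite{gr} the function is bounded above near $x$.
\end{proof}

\subsection{The cones}\label{cones}

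Since $D$ is of tube type, $T_oD$ is a simple complex Jordan algebra of rank $r$. Let $N$ be its norm. According to the type of $D$ it is a non-degenerate quadratic form, a determinant, a Pfaffian or Cartan's cubic. We will use the following standard facts, see~\cite{fk,mok1}.
\begin{itemize}
\item[(N1)] $N$ is irreducible of degree $r$. The stabilizer $G_o$ multiplies $N$ by a character $\chi$. The identity component of $G_o$ acts irreducibly on $T_oD$, and it is the product of a semisimple group and the circle of scalars.
\item[(N2)] Every $v\in T_oD$ is tangent to a totally geodesic polydisc $\Delta^r\subset D$ centred at $o$, and the action of $SL_2(\RR)^r$ on $\Delta^r$ is induced by a homomorphism to $G^0$. If $N(v)=0$ then one of the $r$ coordinates of $v$ vanishes.
\item[(N3)] The non-zero vectors at which $N$ has multiplicity $r-1$ are those of rank one. They are the vectors tangent to the lines of $\check D$ through $o$.
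\end{itemize}
Translating $\{N=0\}$ by $G$ we get a cone $\cC_z\subset T_zD$ for each $z\in D$. By~(N1) the characters $\chi^n$ and $\det^r$ agree on the identity component of $G_o$, hence their squares agree on $G_o$. Thus $N^{2n}$ defines a $G$-invariant section
\begin{equation}\label{theta}
\theta\in H^0\bigl(D,\Sym^{2rn}\Omega^1_D\otimes(\Omega^n_D)^{\otimes(-2r)}\bigr),
\end{equation}
whose zero set in $T_zD$ is $\cC_z$. Tensors of this kind are studied in~\cite{cds}. By invariance $\|\theta(v)\|\le C|v|^{2rn}$ for a constant $C$.

By~(N3) the cone $\cC_z$ determines the directions of the lines through $z$. Hence the extension theorem of Ochiai~\cite{ochiai} and Hwang--Mok~\cite{hm} gives the following statement. For $r=2$ it is Liouville's theorem on conformal maps.

\begin{thm}\label{liouville}
A biholomorphism between connected open subsets of admissible domains $D'$ and $D$, whose differential carries the cones $\cC'$ onto the cones $\cC$, is the restriction of an isomorphism $\check D'\to\check D$.
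\end{thm}

\section{Construction of a symmetric differential}\label{tensors}

For $R>0$ let $X_{<R}\subset X$ be the image of the set of $z\in D$ such that $\dist(z,\gamma z)<R$ for some $\gamma\in\Gamma\setminus\{1\}$.

\begin{dfn}
The lattice $\Gamma$ is {\it good} if there exist $m>0$ and a non-zero modular form $F$ of weight $2rm$ such that $F\theta^m$ descends to a symmetric differential which is holomorphic on a smooth projective model of $X$.
\end{dfn}

This section is devoted to the following criterion.

\begin{prp}\label{criterion}
There exist $R,\eta>0$, depending only on $D$, such that every lattice with $\vol(X_{<R})\le\eta\vol(X)$ is good.
\end{prp}

\subsection{Jacobians}

Let $V$ be the space of modular forms of weight $2$ with bounded norm. Let $F_1,\ldots,F_q$ be a basis of $V$, orthonormal for $\int_X\|F\|^2d\mu$, and put $\bF:=(F_1,\ldots,F_q)$. For $I\subset\{1,\ldots,q\}$ of cardinality $n+1$ let
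\begin{equation}
J_I:=\det\,(F_i,\partial_1F_i,\ldots,\partial_nF_i)_{i\in I}.
\end{equation}
By the chain rule $J_I$ is a modular form of weight
\[
\nu:=2(n+1)+1.
\]
We set $|J|^2:=\sum_I|J_I|^2$ and $\|J\|^2:=\sum_I\|J_I\|^2$. If some $J_I$ is non-zero, we let $\varphi$ and $\psi$ be the rational maps from $X$ to projective spaces defined by the $F_i$ and by the $J_I$ respectively.

\begin{lmm}\label{cramer}
There is a constant $C$, depending on $\Gamma$, such that
\begin{equation}
\|J\|(z)\cdot|v|\le C\,|d\varphi(v)|_{FS}
\end{equation}
whenever $\bF(z)\ne0$ and $v\in T_zD$. Here $FS$ is the Fubini--Study metric.
\end{lmm}
\begin{proof}
Let $\nabla$ be the Chern connection. The norm of $\bF$ is bounded on $D$. By Cauchy's estimates at $o$ and homogeneity, so is the norm of $\nabla\bF$. We may assume that $v=e_1$ is the first vector of an orthonormal basis $e_1,\ldots,e_n$ of $T_zD$. Up to a constant factor $\|J\|$ is equal to
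\[
\|\bF\wedge\nabla_{e_1}\bF\wedge\cdots\wedge\nabla_{e_n}\bF\|\le\|\bF\wedge\nabla_{v}\bF\|\prod_{j=2}^n\|\nabla_{e_j}\bF\|.
\]
The lemma follows because $\|\bF\wedge\nabla_v\bF\|=\|\bF\|^2|d\varphi(v)|_{FS}$.
\end{proof}

Next we show that away from $X_{<R}$ the map $\psi$ almost preserves volume, up to the factor $\nu^n$. The convergence of Bergman kernels on which this rests is familiar for towers of covers, see for instance~\cite{yeung}.

\begin{lmm}\label{bergman}
Given $\eta>0$ there exists $R$, depending only on $D$ and $\eta$, such that at each point of $D$ lying over $X\setminus X_{<R}$ we have $|J|\ne0$ and
\begin{equation}\label{almost}
\Bigl(\frac{i}{2\pi}\partial\ov\partial\log|J|^2\Bigr)^n\ge(1-\eta)(\nu\omega)^n.
\end{equation}
\end{lmm}
\begin{proof}
For a suitable constant $c>0$ the kernel $\kappa(z,w):=cK(z,w)^2$ reproduces all forms of weight $2$ with bounded norm:
\begin{equation}\label{reproduce}
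F(w)=\int_DF(z)\,\ov{\kappa(z,w)}\,K(z,z)^{-2}d\mu(z).
\end{equation}
Indeed $K(\cdot,o)$ is constant, so for $w=o$ this is the mean value property for the circle action. The general case follows by homogeneity. The function
\[
\|\kappa\|(z,w):=\frac{|\kappa(z,w)|}{K(z,z)K(w,w)}
\]
is symmetric and $G$-invariant. Its integral in either variable against $d\mu$ is $c$, by the reproducing property of $K$. By homogeneity there is also a constant $C_0$ such that every form $F$ of weight $2$ satisfies
\begin{equation}\label{submean}
\|F\|(z)\le C_0\int_{\dist(x,z)<1}\|F\|(x)\,d\mu(x).
\end{equation}

Let $j_\gamma$ be the Jacobian determinant of $\gamma$, and consider the Poincar\'e series
\[
\kappa_\Gamma(z,w):=\sum_{\gamma\in\Gamma}\kappa(\gamma z,w)j_\gamma(z)^2.
\]
Its norm is at most $\sum_\gamma\|\kappa\|(\gamma^{-1}w,z)$. By~(\ref{submean}) this sum is at most $C_0c$ times the number of $\gamma$ with $\dist(w,\gamma w)\le2$. Hence $\kappa_\Gamma(\cdot,w)\in V$. Unfolding the integral over $X$ and using~(\ref{reproduce}), we see that $\kappa_\Gamma$ is the reproducing kernel of $V$. Thus $\kappa_\Gamma(z,w)=\sum_iF_i(z)\ov{F_i(w)}$. The Cauchy--Binet formula gives
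\begin{equation}\label{binet}
|J|^2(z)=\det\bigl(\partial_{z_a}\partial_{\ov w_b}\kappa_\Gamma\bigr)_{0\le a,b\le n}\Big|_{w=z},
\end{equation}
where the index $0$ means that no derivative is taken. If $\kappa_\Gamma$ is replaced by $\kappa$, the right-hand side becomes
\begin{equation}\label{model}
\kappa(z,z)^{n+1}\det\bigl(\partial_a\ov\partial_b\log\kappa(z,z)\bigr)_{1\le a,b\le n}=c'K(z,z)^\nu,\qquad c'>0.
\end{equation}

After conjugating $\Gamma$ we may assume that the given point is $o$. Thus $\dist(o,\gamma o)\ge R$ for $\gamma\ne1$. Let $R>4$, and let $z,w$ be within distance $1$ of $o$. The unit balls centred at the points $\gamma z$, $\gamma\ne1$, are pairwise disjoint and lie at distance at least $R-3$ from $w$. By~(\ref{submean})
\[
\|\kappa_\Gamma-\kappa\|(z,w)\le C_0\int_{\dist(x,w)\ge R-3}\|\kappa\|(x,w)\,d\mu(x).
\]
The right-hand side is independent of $w$ and $\Gamma$, and it tends to $0$ as $R\to\infty$. The kernels are holomorphic in $(z,\ov w)$, so each derivative of $\kappa_\Gamma-\kappa$ at $(o,o)$ tends to $0$ uniformly in $\Gamma$. By~(\ref{binet}) and~(\ref{model}) the number $|J|^2(o)$ tends to a positive limit, and $\frac{i}{2\pi}\partial\ov\partial\log|J|^2$ at $o$ tends to $\nu\omega$.
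\end{proof}

\subsection{Multiples of a small base locus}

\begin{lmm}\label{amplify}
Let $Y$ be a smooth projective variety of dimension $n$. Let $A$ and $M$ be base-point free divisors such that $B:=A-M$ is effective. Let $t$ be a positive integer such that
\begin{equation}\label{small}
n(1+t)^n(A^n-M^n)<A^n.
\end{equation}
Then $H^0(Y,m(A-tB))\ne0$ for all large $m$.
\end{lmm}
\begin{proof}
The $n$ numbers $A^{n-1-i}M^iB$ are non-negative and their sum is $A^n-M^n$. Therefore
\begin{equation}\label{mixed}
(A+tM)^{n-1}B\le(1+t)^{n-1}(A^n-M^n).
\end{equation}
For $0\le j<tm$ the divisor
\[
m(A+tM)-(mA-jB)=jA+(tm-j)M
\]
is base-point free, so it has a section which is not a zero-divisor on the scheme $B$. Hence $h^0(\cO_B(mA-jB))\le h^0(\cO_B(m(A+tM)))$. The exact sequences
\[
0\to\cO_Y(mA-(j+1)B)\to\cO_Y(mA-jB)\to\cO_B(mA-jB)\to0
\]
and asymptotic Riemann--Roch for nef divisors now give
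\begin{align*}
h^0(m(A-tB))&\ge h^0(mA)-tm\,h^0(\cO_B(m(A+tM)))\\
&=\frac{m^n}{n!}\bigl(A^n-nt(A+tM)^{n-1}B\bigr)+O(m^{n-1}).
\end{align*}
The leading coefficient is positive by~(\ref{small}) and~(\ref{mixed}).
\end{proof}

\subsection{Proof of Proposition~(\ref{criterion})}

Put $t:=n\nu$ and choose $\eta>0$ with $2\eta n(1+t)^n<1$. Let $R$ be given by Lemma~(\ref{bergman}). These constants depend only on $D$. Assume that $\vol(X_{<R})\le\eta\vol(X)$. In particular the $J_I$ are not all zero.

Choose $\ell$ such that $L:=L_{\ell\nu}$ is as in~(M1). The forms $J_I^\ell$ are sections of $L$. Let $\rho\colon Y\to X^*$ be a birational morphism from a smooth projective variety such that $\varphi$ and $\psi$ are morphisms on $Y$, and the common zero scheme of the $\rho^*J_I^\ell$ is a divisor $B$. Let $A$ be a divisor of $\rho^*L$ and $M:=A-B$. Both are base-point free, and $\cO_Y(M)\cong\psi^*\cO(\ell)$. On a dense open set the Fubini--Study form pulls back by $\psi$ to the semipositive form $\frac{i}{2\pi}\partial\ov\partial\log|J|^2$. By~(\ref{almost}) and~(M2)
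\[
M^n\ge(1-\eta)(\ell\nu)^n\int_{X\setminus X_{<R}}\omega^n\ge(1-\eta)^2A^n\ge(1-2\eta)A^n.
\]
Thus~(\ref{small}) holds. Choose a large multiple $m$ of $2r$ and a non-zero section of $m(A-tB)$. Since $X^*$ is normal, this section is a modular form $F$ of weight $k:=m\ell\nu$.

\begin{clm}\label{decay}
There is a constant $C$ such that $\|F\|\le C\|J\|^{nk}$ on $X$.
\end{clm}
\begin{proof}
Since $Y$ is compact it suffices to work near a point $y\in Y$. Let $s$ generate $L$ near $\rho(y)$, and let $\beta$ be an equation of $B$ near $y$. Then $J_I^\ell=\beta u_Is$, where the $u_I$ are holomorphic functions without common zeros. Moreover $F=\beta^{mt}us^m$ with $u$ holomorphic. Hence near $y$
\[
\|F\|\le C_1|\beta|^{mt}\|s\|^m\le C_2\|J\|^{\ell mt}\|s\|^{-m(t-1)}.
\]
The last factor is bounded by Lemma~(\ref{below}), and $\ell mt=nk$.
\end{proof}

By~(\ref{theta}) the product $\sigma:=F\theta^{k/2r}$ is a $\Gamma$-invariant symmetric differential of degree $nk$ on $D$. It descends to the locus in $X$ over which $\Gamma$ acts freely, and hence to a dense Zariski-open subset of $Y$. Claim~(\ref{decay}) and Lemma~(\ref{cramer}) show that on such a subset
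\[
|\sigma(v)|\le C_3\bigl(\|J\|\cdot|v|\bigr)^{nk}\le C_4|d\varphi(v)|_{FS}^{nk}.
\]
Since $\varphi$ is a morphism on $Y$, the coefficients of $\sigma$ are locally bounded on $Y$. By Riemann's extension theorem $\sigma$ is holomorphic on $Y$. Thus $\Gamma$ is good. \qed

\section{Proof of Theorems~(\ref{thmk3}) and~(\ref{thmmain})}

\subsection{Maps to the quotient by a good lattice}

The next result holds for every lattice. It belongs to Mok's theory of characteristic bundles~\cite{mok1,mok2}; for orthogonal groups see also the vanishing theorems of Ma~\cite{ma}. We give a proof which covers all the cases that we need.

\begin{prp}\label{vanishing}
Let $\Gamma<G$ be a lattice and $\sigma$ a symmetric differential of degree $p>0$ on a smooth projective model of $X$. Then the pull-back of $\sigma$ to $D$ vanishes on every cone $\cC_z$.
\end{prp}
\begin{proof}
Symmetric differentials pull back under dominant rational maps of smooth projective varieties. Hence we may assume that $\Gamma$ and $\ov X$ are as in~(M3), and that $\sigma$ is holomorphic on $\ov X$. Fix $v\in\cC_o$ and consider the continuous function
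\[
u\colon\Gamma\backslash G^0\to\CC,\qquad u(x):=\sigma(x_*v).
\]
We must prove that $u=0$.

The function $\lambda:=\log(1+|u|^2)$ is integrable. Indeed by~(M3) it is $O(\log|\log|t||)$ near the boundary of $\ov X$, and by the Schwarz lemma the invariant volume form is dominated there by a multiple of the Poincar\'e volume form of a punctured polydisc.

By~(N2) we may assume that $v$ is tangent to $\Delta^{r-1}\times\{0\}\subset\Delta^r$. Let $H<G^0$ be the image of the last factor of $SL_2(\RR)^r$. It acts trivially on the first $r-1$ coordinates. Therefore for each $x$ there is a holomorphic function $\phi_x$ on the last disc such that $u(xh)=\phi_x(h\cdot0)$ for $h\in H$. Let $k_\alpha\in H$ act on that disc as the rotation by $\alpha$. Since $\log(1+|\phi_x|^2)$ is subharmonic,
\begin{equation}\label{mean}
\lambda(x)\le\frac1{2\pi}\int_0^{2\pi}\lambda(xk_\alpha h)\,d\alpha,\qquad h\in H.
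\end{equation}
The two sides have the same finite integral over $\Gamma\backslash G^0$, so equality holds for all $x$ and $h$. The Laplacian of $\log(1+|\phi_x|^2)$ is $4|\phi_x'|^2/(1+|\phi_x|^2)^2$. Hence equality in~(\ref{mean}) forces $\phi_x$ to be constant.

Thus $u$ is invariant under the closed non-compact subgroup $H$. By Moore's ergodicity theorem (Theorem~2.2.6 of~\cite{zimmer}) it is constant. On the other hand the scalar $e^{i\alpha}\in G_o$ multiplies $u$ by $e^{ip\alpha}$. It follows that $u=0$.
\end{proof}

\begin{prp}\label{rigid}
A good lattice has the property stated in Theorem~(\ref{thmmain}).
\end{prp}
\begin{proof}
Let $\sigma=F\theta^m$ be as in the definition of a good lattice, and let $f\colon X'\dra X$ be dominant. Let $\pi\colon D\to X$ and $\pi'\colon D'\to X'$ be the quotient maps. Let $\mathcal U\subset D'$ be the preimage of a dense Zariski-open subset of $X'$ which $f$ maps regularly into the locus over which $\Gamma$ acts freely. The set $\mathcal U$ is $\Gamma'$-invariant. It is connected, being the complement of a proper analytic subset.

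Near a general point of $\mathcal U$ the map $f\circ\pi'$ lifts to a submersion $\wt f$ into $D$, whose image avoids the zeros of $F$. The differential $f^*\sigma$ is holomorphic on a smooth projective model of $X'$. Proposition~(\ref{vanishing}) gives
\begin{equation}\label{inclusion}
d\wt f(\cC'_z)\subset\cC_{\wt f(z)}
\end{equation}
for all $z$ near that point. Let $N'$ and $N$ be the irreducible equations of these two cones. Since $d\wt f$ is surjective, $N\circ d\wt f$ is an irreducible polynomial. By~(\ref{inclusion}) it is divisible by $N'$, and hence proportional to $N'$. Thus $N'$ is invariant under translation by $\ker d\wt f$. The translations preserving $N'$ form a proper subspace which is invariant under the stabilizer of $z$, so they are trivial by~(N1). We conclude that $d\wt f$ is an isomorphism and that~(\ref{inclusion}) is an equality. By Theorem~(\ref{liouville}) the germ $\wt f$ extends to an isomorphism $g\colon\check D'\to\check D$.

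The map $\pi$ is a Galois covering over $f(\pi'(\mathcal U))$. Therefore the lift $\wt f$ can be continued along every path in $\mathcal U$, and every continuation coincides with $g$. Thus $g(\mathcal U)\subset D$ and $\pi\circ g=f\circ\pi'$ on $\mathcal U$. If $\gamma'\in\Gamma'$ then $g\circ\gamma'$ is another lift of $f\circ\pi'$. Hence $g\circ\gamma'=\gamma\circ g$ for some $\gamma\in\Gamma$, that is
\[
g\Gamma'g^{-1}\subset\Gamma.
\]

It remains to check that $g(D')=D$. View $\Aut(\check D')$ and $\Aut(\check D)$ as real algebraic groups. By Borel's density theorem (Theorem~3.2.5 of~\cite{zimmer}) the Zariski closures of $\Gamma'$ and $\Gamma$ have the same Lie algebras as $G'$ and $G$. Thus $g(G')^0g^{-1}\subset G^0$. Equality holds because both groups are connected of dimension $\dim_\CC\Aut(\check D)$. Taking the orbit of a point of $\mathcal U$ we get $g(D')=D$.
\end{proof}

\subsection{Inclusions between the groups $\Gamma_d$}

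An isomorphism $D_e\to D_d$ is induced by an isometry $g\colon\Lambda_e\otimes\RR\to\Lambda_d\otimes\RR$, unique up to sign. For a non-isotropic vector $\delta$ let $s_\delta$ be the reflection in $\delta^\perp$. If $\delta\in\Lambda_e$ is a {\it root}, meaning that $(\delta,\delta)=-2$, then $s_\delta(x)=x+(x,\delta)\delta$ and $s_\delta\in\wt O^+(\Lambda_e)$.

\begin{prp}\label{lattices}
Let $g$ be as above. Then $g\Gamma_eg^{-1}\subset\Gamma_d$ if and only if $e=dk^2$ for a positive integer $k$ and $g=h\circ\iota_k$ with $h\in O^+(\Lambda_d)$.
\end{prp}
\begin{proof}
Suppose that $g=h\circ\iota_k$. Then $g$ gives inclusions $\Lambda_e\subset\Lambda_d\subset\Lambda_d^\vee\subset\Lambda_e^\vee$. An isometry of $\Lambda_e$ acting trivially on $\Lambda_e^\vee/\Lambda_e$ preserves $\Lambda_d$ and acts trivially on $\Lambda_d^\vee/\Lambda_d$. Hence $g\Gamma_eg^{-1}\subset\Gamma_d$.

Conversely suppose that $g\Gamma_eg^{-1}\subset\Gamma_d$. Then
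\begin{equation}\label{integral}
s_{g\delta}=gs_\delta g^{-1}\in O(\Lambda_d)\qquad\text{for every root }\delta\in\Lambda_e.
\end{equation}
Let $E\subset\Lambda_e$ be one of the summands $E_8(-1)$, and let $\delta_0\in E$ be a root. By~(\ref{integral}) the line through $g\delta_0$ is rational. Choose a real number $c>0$ such that $cg\delta_0$ is a primitive vector of $\Lambda_d$. The Weyl group of $E$ is transitive on roots. Thus~(\ref{integral}) shows that $cg\delta$ is a primitive vector of $\Lambda_d$ for every root $\delta\in E$. It follows that $E':=cg(E)$ is a sublattice of $\Lambda_d$ isometric to $E_8(-m)$, where $m=c^2$ is a positive integer.

Let $x\in\Lambda_d$ and $\delta'=cg\delta$, with $\delta$ a root of $E$. The vector $s_{\delta'}(x)-x=(x,\delta')\delta'/m$ belongs to $\Lambda_d$, so $m$ divides $(x,\delta')$. Since $E_8$ is unimodular, the orthogonal projection of $x$ to $E'\otimes\QQ$ belongs to $E'$. Hence $E'$ is an orthogonal summand of $\Lambda_d$, and $(\ZZ/m)^8$ is a summand of the cyclic group $\Lambda_d^\vee/\Lambda_d$. Therefore $m=1$ and $g(E)\subset\Lambda_d$.

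Choose a root $\delta\in E$ with $(\delta,\delta_0)=1$. If $x\in E^\perp\subset\Lambda_e$ is isotropic, then $\delta+x$ is a root and
\[
s_{\delta+x}(\delta_0)=\delta_0+\delta+x.
\]
By~(\ref{integral}) we get $gx\in\Lambda_d$. The even lattice $E^\perp$ has a summand $U$, so it is generated by isotropic vectors. Thus $g(\Lambda_e)\subset\Lambda_d$. If $k$ is the index, comparison of discriminants gives $e=dk^2$.

Finally $g^{-1}(\Lambda_d)/\Lambda_e$ and $\iota_k^{-1}(\Lambda_d)/\Lambda_e$, where $\iota_k$ is extended linearly, are subgroups of order $k$ of the cyclic group $\Lambda_e^\vee/\Lambda_e$. Hence they are equal. It follows that $h:=g\circ\iota_k^{-1}$ preserves $\Lambda_d$. It also preserves $D_d$, so $h\in O^+(\Lambda_d)$.
\end{proof}

\subsection{The proofs}

It remains to know that the hypothesis of Proposition~(\ref{criterion}) almost always holds.

\begin{prp}\label{thin}
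Given $D$ and $R,\eta>0$, all but finitely many conjugacy classes of lattices $\Gamma<G$ satisfy $\vol(X_{<R})\le\eta\vol(X)$.
\end{prp}

If $G$ is connected, as it is for $D=D_d$, this is a theorem of Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet~\cite{seven}. We will deal with the second component of $G$ at the end.

Theorem~(\ref{thmmain}) follows from Propositions~(\ref{criterion}), (\ref{thin}) and~(\ref{rigid}).

We turn to Theorem~(\ref{thmk3}). The domains $D_d$ are all isomorphic to one admissible domain. By Proposition~(\ref{lattices}) the lattices $\Gamma_d$ are pairwise non-conjugate. Hence there is $d_0\ge2$ such that Theorem~(\ref{thmmain}) applies to $\Gamma_d$ for all $d\ge d_0$. For such $d$ every dominant rational map $\cF_{2e}\dra\cF_{2d}$ is induced by an isometry $g$ with $g\Gamma_eg^{-1}\subset\Gamma_d$. By Proposition~(\ref{lattices}) we have $e=dk^2$, and the map is $h\circ\pi_k$ for some $h\in W_d$. These $2^{\tau(d)-1}$ maps are distinct because $\pi_k$ is surjective and $W_d$ acts faithfully. This proves Theorem~(\ref{thmk3}).

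\vskip 2mm\noindent
{\bf Proof of Proposition~(\ref{thin}).}
Suppose that pairwise non-conjugate lattices $\Gamma_1,\Gamma_2,\ldots$ in $G$ violate the inequality. (In this proof the subscript is only an index.) Put $\Gamma^0_j:=\Gamma_j\cap G^0$. A lattice has finite index in its normalizer, so only finitely many lattices have a given intersection with $G^0$. Passing to a subsequence, we may assume that the $\Gamma^0_j$ are pairwise non-conjugate.

Let $H_j:=x^{-1}\Gamma_jx$, where $x$ is a random point of $\Gamma^0_j\backslash G^0$. The ratio $\vol(X_{<R})/\vol(X)$ for $\Gamma_j$ is the probability that some non-trivial element of $H_j$ moves $o$ by less than $R$. The group $G^0$ is simple of real rank at least $2$, so it has property~(T). Theorems~1.5 and~4.4 of~\cite{seven} then state that the corresponding probability for $H_j\cap G^0$ tends to $0$, and that $H_j\cap G^0$ converges in law to the trivial group in the Chabauty topology.

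The Chabauty space of closed subgroups of $G$ is compact. Hence we may assume that $H_j$ converges in law to a random subgroup $H$, whose law is invariant under conjugation by $G^0$. Since $G^0$ is open and closed, $H\cap G^0$ is almost surely trivial. Thus $H$ is trivial or is generated by an involution.

Suppose that the second case has positive probability. There are finitely many $G^0$-conjugacy classes of involutions in $G$, so one of them carries a non-zero finite invariant measure. If $\gamma$ belongs to that class, its centralizer has finite covolume in $G^0$. By Borel's density theorem $\gamma$ centralizes $G^0$. Then $\gamma$ commutes with the symmetry of $D$ at every point, and so it fixes every point. This is absurd.

Therefore $H$ is almost surely trivial. The set of elements of $G\setminus G^0$ moving $o$ by at most $R$ is compact, and meeting a compact set is a closed condition on subgroups. Hence the probability that $H_j$ meets this set tends to $0$. Thus the ratio $\vol(X_{<R})/\vol(X)$ for $\Gamma_j$ tends to $0$, a contradiction. \qed

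\end{document}
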